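# Unknotting nonorientable surfaces one crosscap at a time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the theorem of Conway, Orson and Powell that a nonorientable surface in $S^4$ with knot group $\mathbb Z_2$ is topologically unknotted if its normal Euler number is non-extremal or its genus is at most 3. We also prove their version for surfaces in the 4-ball. Freedman's embedding theorem splits off standard projective planes one at a time, and a Euclidean algorithm handles the last one. The same proof covers every genus up to 8, which is optimal, and all smooth closed surfaces.

## 1. Introduction

We work in the topological category, with locally flat embeddings. A *$\mathbb Z_2$-surface* is a compact connected nonorientable surface $F$ whose complement has fundamental group $\mathbb Z_2$. It is either closed in $S^4$ or properly embedded in $B^4$ with boundary a knot $K$. Write $h=\dim H_1(F;\mathbb Z_2)$ for its genus and $e$ for its normal Euler number. We call $e$ *extremal* if $|e-2\sigma(K)|=2h$, where $\sigma(K)$ is read as $0$ in the closed case.

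Let $L(F)$ be the intersection lattice of the double cover branched along $F$. A lattice is *diagonal* if it is an orthogonal sum of copies of $\langle1\rangle$ and $\langle-1\rangle$.

The two standard projective planes $P_{\pm1}\subset S^4$ are obtained by pushing an unknotted band with one half-twist from $S^3$ into one hemisphere and capping it with a trivial disc in the other. We label them so that $L(P_\varepsilon)=\langle\varepsilon\rangle$. A closed surface is *unknotted* if it is isotopic to a connected sum of these.

### Previous results

Lawson [La] proved that closed $\mathbb Z_2$-surfaces with $h=1$ are unknotted. Kreck [K1], building on [FKV], treated smooth surfaces with $(h,e)=(2,0)$ or $(10,\pm16)$. Conway, Orson and Powell [COP, Theorems A and B] proved the following when $e$ is non-extremal or $h\le3$.

* **(A)** A closed $\mathbb Z_2$-surface is unknotted.
* **(B)** A $\mathbb Z_2$-surface in $B^4$ with $|\det K|=1$ is determined up to isotopy rel boundary by $K$, $h$ and $e$.

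Pencovitch [Pe] extended their computations to $h=4,5$, and showed that the last step of the method fails for $h=6,7$. Conway and Galvin [CG] constructed knotted closed $\mathbb Z_2$-surfaces for every $h\ge9$. The extremal cases $h=6,7,8$ remained open; see the introductions of [CG] and [Co]. As far as I know, the proof in [COP] is the only existing proof of (A) and (B).

### What is new

**Theorem 1.** *Let $F_0,F_1$ be $\mathbb Z_2$-surfaces, either both closed in $S^4$, or both in $B^4$ with the same boundary $K$, where $|\det K|=1$. If $L(F_0)$ and $L(F_1)$ are isometric and diagonal, then $F_0$ and $F_1$ are ambiently isotopic rel boundary.*

**Corollary 2.** *Statements (A) and (B) hold whenever $e$ is non-extremal or $h\le8$. A closed $\mathbb Z_2$-surface $F$ is unknotted if and only if $L(F)$ is diagonal. Every smooth closed $\mathbb Z_2$-surface is topologically unknotted.*

The proof in [COP] compares two exteriors of arbitrary genus. It first matches their spin structures, using Guillou–Marin and Kirby–Taylor forms. It then analyses an obstruction in Kreck's monoid $\ell_5(\mathbb Z[\mathbb Z_2])$, using Wall's $L$-groups, the work of Crowley and Sixt, a theorem of Nikulin and a computer calculation.

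None of these tools is used here. The new step is Proposition 4, which lowers the genus by embedding a single disc. Together with Lawson's theorem, it already proves (A). We nevertheless prove the genus one case directly, so that we obtain (B) and assume no earlier unknotting theorem. In genus one the spin condition is automatic and the algebra is elementary. We do not treat the further Theorems C and E of [COP].

Some ingredients are borrowed. Membranes go back to Rokhlin and Guillou–Marin, and a ball like the one in Proposition 4 is used in [Ba]. Lemma 3 reproves facts found in [K1, COP]. The gluing of exteriors in Section 5 follows [FKV, K1, COP]. Cancellation by transvections is a method of Wall and of Hambleton and Kreck [HK].

## 2. Notation and quoted results

Let $\Lambda=\mathbb Z[T]/(T^2-1)$. For $a\in\Lambda$, let $a_+,a_-\in\mathbb Z$ be its values at $T=1$ and $T=-1$. They determine $a$ and have the same parity, and we call $a$ *odd* or *even* accordingly. The units of $\Lambda$ are $\pm1,\pm T$.

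Let $N$ be an oriented 4-manifold with $\pi_1N=\{1,T\}$. We identify $\pi_2N=H_2(\tilde N)$. Every sphere or proper disc $A$ in $N$ comes with an oriented lift $\tilde A$. For $y\in\pi_2N$ put
$$\lambda(A,y)=\tilde A\cdot y+(\tilde A\cdot Ty)\,T\in\Lambda .$$
On $\pi_2N$ this is a symmetric $\Lambda$-bilinear form. We write $A+y$ for the result of tubing $A$ to a sphere representing $y$.

We use the following general results.

**(F1) Foundations** [FQ, Chapters 8, 9]. Transversality and general position hold in topological 4-manifolds. Surfaces have normal bundles, which are unique and may be prescribed on the boundary. Hence connected sums of surfaces are well defined [Li]. On a nonorientable surface the orientation of the summing disc is immaterial, since the disc can be slid around a one-sided loop.

Call two surfaces *equivalent* if they are related by an orientation-preserving ambient homeomorphism that is the identity on the boundary. In $B^4$ and $S^4$, equivalent surfaces are ambiently isotopic rel boundary, by the Alexander trick and the stable homeomorphism theorem.

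**(F2) Freedman's embedding theorem** [FQ, §10.5], [KPRT, Theorem 1.2]. *Let $N$ be spin with $\pi_1N=\mathbb Z_2$, and let $A$ be a generically immersed sphere or proper disc. Suppose that $\tilde A\cdot T\tilde A=0$ and that $\lambda(A,y)=1$ for some $y\in\pi_2N$. Then $A$ is homotopic rel boundary to an embedding $A'$ such that $\pi_1(N\setminus A')\to\pi_1N$ is an isomorphism.*

To match this with the usual statement, note that $\tilde A\cdot T\tilde A$ is twice the coefficient of $T$ in Wall's self-intersection number of $A$. The other coefficient can be removed by cusp homotopies. Since $N$ is spin, $y$ has a framed representative, so there is no Kervaire–Milnor obstruction. Finite groups are good, so we obtain $A'$ with a geometrically dual sphere, which kills its meridian.

**(F3) The $s$-cobordism theorem** [FQ, Theorem 7.1A]. *A compact 5-dimensional $h$-cobordism rel boundary with fundamental group $\mathbb Z_2$ is a product rel boundary.* Here we use $\mathrm{Wh}(\mathbb Z_2)=0$.

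**(F4) Stable classification** [K2, Theorem 2]. *Let $X_0,X_1$ be compact oriented 4-manifolds with equal Euler characteristics, and let $g\colon\partial X_0\to\partial X_1$ be an orientation-preserving homeomorphism. Suppose that $M=X_0\cup_g-X_1$ is spin with signature zero, and that both inclusions induce isomorphisms $\pi_1X_i\cong\pi_1M\cong\mathbb Z_2$. Then for some $k$, the map $g$ extends to a homeomorphism*
$$X_0\,\#\,k(S^2\times S^2)\to X_1\,\#\,k(S^2\times S^2).$$

Kreck's hypothesis is that $M$ vanishes in $\Omega_4^{\mathrm{TopSpin}}(B\mathbb Z_2)$. This group is $\mathbb Z$, detected by the signature. Indeed, the only other terms of degree 4 in the Atiyah–Hirzebruch spectral sequence are $E^2_{2,2}$ and $E^2_{3,1}$. They are killed by the differentials dual to $Sq^2t^2=t^4$ and $Sq^2t^3=t^5$, where $t$ generates $H^1(B\mathbb Z_2;\mathbb Z_2)$.

**(F5) The signature formula** [GL]. *We have $\sigma(L(F))=\sigma(K)-e/2$.* For locally flat surfaces, cap off with a pushed-in Seifert surface and apply [GKS, Theorem 1].

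## 3. Membranes

In Sections 3 and 4, $F\subset B^4$ is a $\mathbb Z_2$-surface with $|\det K|=1$. Let $\nu$ be its normal disc bundle and $X$ its exterior. The manifold $X$ is spin, and a meridian generates $\pi_1X$. The double branched cover is $\Sigma=\tilde X\cup\tilde\nu$, where $\tilde\nu$ is a disc bundle over $F$ on whose fibres $T$ acts by $-1$. Put $L=L(F)=H_2(\Sigma)$, and let $j\colon\pi_2X\to L$ be induced by inclusion.

The manifold $\Sigma$ is simply connected, its boundary is a homology sphere, and $\chi(\Sigma)=2-\chi(F)=1+h$. So $L$ is unimodular of rank $h$. By the transfer, $1+T$ factors through $H_2(B^4)=0$, so $T=-1$ on $L$.

Let $\gamma$ be a simple closed curve in the interior of $F$. A *membrane* on $\gamma$ is a generically immersed proper disc $D$ in $X$ whose boundary is a section of the normal circle bundle over $\gamma$. Membranes exist, because any section becomes null-homotopic in $X$ after adding a meridian if necessary.

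The curves $\partial\tilde D$ and $T\partial\tilde D$ are antipodal sections, so they cobound an annulus made of diameters of the fibres of $\tilde\nu$. Let $\hat D\in L$ be the class of the sphere
$$\tilde D\ \cup\ \text{annulus}\ \cup\ (-T\tilde D).$$
For $x\in\pi_2X$, the definitions give
$$\widehat{D+x}=\hat D+(1-T)jx=\hat D+2jx,\qquad \lambda(D,x)_-=\hat D\cdot jx. \tag{1}$$

If $E$ is a membrane on $\delta$, then
$$\hat D\cdot\hat E\equiv\gamma\cdot\delta\pmod 2. \tag{2}$$
To see this, put the curves and membranes in general position. The two annuli then meet transversely once over each point of $\gamma\cap\delta$. The remaining intersections come in pairs, one pair over each point of $D\cap E$.

View $F$ as a disc with $h$ crosscaps. Let $\gamma_1,\dots,\gamma_h$ be their cores, and choose membranes $D_i$ on them. By (2), the classes $\hat D_i$ are orthonormal mod 2. They therefore form a basis of $L/2L$.

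**Lemma 3.** *The lattice $L$ is odd, and the image of $j$ is the set of vectors of even square. If $h=1$, then $j$ is injective.*

*Proof.* The class $\hat D_1$ has odd square, so the vectors of even square form a subgroup of index 2. This subgroup contains the image of $j$, because $\tilde X$ is spin.

The Thom isomorphism gives $H_i(\Sigma,\tilde X)\cong H_{i-2}(F;\mathbb Z^w)$, with coefficients twisted by $w=w_1(F)$. For $i=2$ this group is $\mathbb Z_2$, so the image of $j$ has index 2. For $i=3$ and $F$ a Möbius band the group is zero, so $j$ is injective. ∎

## 4. Splitting off a crosscap

**Proposition 4.** *Let $v\in L$ satisfy $v\cdot v=\varepsilon=\pm1$, and suppose that the lattice $v^\perp$ is odd. Then $F=F'\#P_\varepsilon$ for a $\mathbb Z_2$-surface $F'$ with boundary $K$ and $L(F')\cong v^\perp$.*

*Proof.* **Step 1: a membrane representing $v$.** Let $I$ be the set of indices $i$ for which $v\cdot\hat D_i$ is odd. It is nonempty because $v\notin2L$. It also omits some index $l$. Otherwise $v\cdot y\equiv y\cdot y \pmod 2$ would hold on a basis of $L/2L$, hence for all $y$, and $v^\perp$ would be even.

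Let $\gamma$ be a simple closed curve that passes once through each crosscap in $I$ and misses the others. Let $D$ be a membrane on $\gamma$. By (2), $\hat D\cdot\hat D_i\equiv v\cdot\hat D_i$ for all $i$, so $\hat D=v+2z$ for some $z\in L$. By (2) again, $\gamma$ is one-sided.

We also have $\hat D=-v+2(z+v)$, and one of $z$ and $z+v$ has even square. After changing the sign of $v$ if necessary, we may therefore assume by Lemma 3 that $z=jx$. Replace $D$ by $D-x$. By (1), we now have $\hat D=v$.

**Step 2: embedding the membrane.** Join $\gamma$ to $\gamma_l$ by an arc. A regular neighbourhood of the union is a disc with two crosscaps. Let $\delta$ be a simple closed curve in it that passes once through both. Then $\delta$ is two-sided and meets $\gamma$ transversely once.

It follows that $\tilde\nu|_\delta$ is a solid torus. Let $R\in H_2(\tilde X)=\pi_2X$ be the class of its boundary. This torus bounds in $\Sigma$, is rotated by $T$, lies in $\partial\tilde X$, and meets $\partial\tilde D$ transversely once. With a suitable orientation, we get
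$$jR=0,\qquad TR=R,\qquad R\cdot R=0,\qquad \lambda(D,R)=1+T .$$

The number $\tilde D\cdot T\tilde D$ is even, say $2n$, since $T$ acts freely on the intersection points. Replace $D$ by $D-nR$. This changes neither $\hat D$ nor $\lambda(D,R)$, and it changes $\tilde D\cdot T\tilde D$ to $2n-n-n=0$.

Next choose $v'\in v^\perp$ of odd square. Then $\varepsilon v+v'$ has even square, so it equals $jy$ for some $y\in\pi_2X$. By (1), $\lambda(D,y)_-=1$. Thus $\lambda(D,y)=1+r(1+T)$ for some integer $r$, and
$$\lambda(D,y-rR)=1 .$$
By (F2), we may now assume that $D$ is embedded, with $\hat D=v$ and $\pi_1(X\setminus D)\cong\mathbb Z_2$.

**Step 3: recognising the summand.** Let $A\subset F$ be a Möbius band neighbourhood of $\gamma$. Let $D\times B^2$ be a tubular neighbourhood of $D$ in $X$, and put
$$Z=\nu|_A\cup(D\times B^2),\qquad\text{so that } Z\cap F=A .$$

The space $\nu|_A$ is a 3-ball bundle over $\gamma$. The section $\partial D$ gives an axis in each fibre, and the framing of $D$ trivialises the plane perpendicular to that axis. This identifies $\nu|_A$ with $\gamma\times[-1,1]\times B^2$, with $D\times B^2$ attached along $\gamma\times\{1\}\times B^2$.

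Hence $Z=D^+\times B^2$ is a 4-ball, where $D^+$ is the disc $D\cup(\gamma\times[-1,1])$. In these coordinates $A$ consists of one diameter of $B^2$ over each point of $\gamma\times\{0\}$. The diameter makes an odd number $m$ of half-turns along $\gamma$. Sliding $\gamma\times\{0\}$ out to $\partial D^+$ shows that $A$ is an unknotted band with $m$ half-twists, pushed in from $\partial Z$. In particular $\partial A$ is the $(2,m)$ torus knot, which has determinant $|m|$.

The preimage $\tilde Z\subset\Sigma$ is $\tilde\nu|_A$ with two 2-handles attached, whose cores are $\tilde D$ and $T\tilde D$. It deformation retracts to the sphere representing $\hat D=v$, so its intersection form is $\langle\varepsilon\rangle$. Therefore $\partial\tilde Z$, which is the double branched cover of $\partial A$, is a homology sphere. This forces $|m|=1$.

Thus $(Z,A)$ is a punctured copy of $(S^4,P_\varepsilon)$. So $F=F'\#P_\varepsilon$, where $F'$ is obtained by replacing $A$ with a trivial disc in $Z$. The branched cover splits accordingly, which gives $L(F')\cong v^\perp$. The surface $F'$ is nonorientable because it contains $\gamma_l$.

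Finally, $B^4\setminus(F\cup\operatorname{int}Z)$ deformation retracts to the exterior of $D$ in $X$, so its fundamental group is $\mathbb Z_2$. The inclusion of an unknot complement into the complement of its trivial disc is an isomorphism on $\pi_1$. By van Kampen's theorem, $\pi_1(B^4\setminus F')\cong\mathbb Z_2$. ∎

## 5. The last crosscap

We begin with the algebra. Fix $k\ge1$ and $\varepsilon=\pm1$. Consider the orthogonal sum
$$V=\mathbb Zx\oplus\bigoplus_{i=1}^k(\Lambda e_i\oplus\Lambda f_i),\qquad Tx=-x,\quad\lambda(x,x)=4\varepsilon(1-T), \tag{3}$$
where $\lambda(e_i,f_i)=1$ and $\lambda(e_i,e_i)=\lambda(f_i,f_i)=0$. Put $q(u)=\frac12\lambda(u,u)\in\Lambda$.

Let $\Gamma$ be the graph whose vertices are the $u\in V$ with $q(u)=0$ and $\lambda(u,V)=\Lambda$. Two vertices $u,u'$ are adjacent if $\lambda(u,u')$ is a unit.

**Lemma 5.** *The graph $\Gamma$ is connected.*

*Proof.* Each $e_i$ is adjacent to $f_i$ and to $f_1+\dots+f_k$. So all the $e_i$ and $f_i$ lie in one component $\Gamma_0$. For $p\in\{e_i,f_i\}$ and $y\perp p$, the Eichler transvection
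$$\tau_{p,y}(u)=u+\lambda(u,p)\,y-\big(\lambda(u,y)+q(y)\lambda(u,p)\big)\,p$$
is an isometry, with inverse $\tau_{p,-y}$. It fixes $p$, so it preserves $\Gamma_0$. It therefore suffices to move any vertex
$$u=nx+\sum_i(a_ie_i+b_if_i)$$
into $\Gamma_0$ by such transvections. Since $\lambda(u,V)=\Lambda$ and $\lambda(x,V)\subset2\Lambda$, some $a_i$ or $b_i$ is odd. Relabel so that $a_1$ is odd.

**Step 1: Euclid's algorithm.** *A pair $(a,c)\in\Lambda^2$ with $a$ odd can be changed to a pair $(d,0)$ by repeatedly adding a multiple of one entry to the other.*

First make $c$ even, by adding $a$ if necessary. Now consider adding $\pm(1+T)$ times one entry to the other. This leaves $(a_-,c_-)$ unchanged, and adds $\pm2$ times one entry of $(a_+,c_+)$ to the other. By parity, $|a_+|\ne|c_+|$ and $a_+\neq0$. So as long as $c_+\ne0$, such a move decreases the larger absolute value. We reach $c_+=0$. The same procedure with $1-T$ then gives $c_-=0$. The resulting $d$ is odd and generates the ideal $a\Lambda+c\Lambda$.

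**Step 2: reduction to one hyperbolic plane.** Among the images of $u$ under products of transvections that have $a_1$ odd, choose one for which the ideal $a_1\Lambda$ is maximal under inclusion. This is possible because $\Lambda$ is Noetherian.

For $i\ge2$ and $c\in\Lambda$, the maps $\tau_{f_1,ce_i}$ and $\tau_{e_1,-cf_i}$ change the pair $(a_1,a_i)$ to
$$(a_1,\ a_i+ca_1)\qquad\text{and}\qquad(a_1+ca_i,\ a_i)$$
respectively. By Step 1 and maximality, $a_1$ divides $a_i$. By symmetry, $a_1$ divides $b_i$.

So $\sum_{i\ge2}(a_ie_i+b_if_i)=a_1y$ for some $y$ orthogonal to $e_1$ and $f_1$. Applying $\tau_{f_1,-y}$ brings $u$ to the form
$$u=nx+ae_1+bf_1,\qquad a\text{ odd}. \tag{4}$$

**Step 3: descent on $|n|$.** The maps $\tau_{f_1,\pm x}$ and $\tau_{e_1,\pm x}$ preserve the form (4), since they change $a$ by elements of $2\Lambda$. They replace $n$ by $n\pm a_-$ and $n\pm b_-$ respectively. Evaluating $q(u)=0$ at $T=-1$ gives
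$$|a_-|\,|b_-|=(2n)^2 .$$
Suppose $n\neq0$. Since $a_-$ is odd, $|a_-|\ne2|n|$. So one of $|a_-|$ and $|b_-|$ lies strictly between $0$ and $2|n|$, and one of the four maps decreases $|n|$.

We thus reach $n=0$. Then $ab=0$, and so $b=0$ because $a_\pm\neq0$. Now $u=ae_1$, and $a$ is a unit because $\lambda(u,V)=\Lambda$. Hence $u$ is adjacent to $f_1$. ∎

**Proposition 6.** *Let $F_0,F_1\subset B^4$ be $\mathbb Z_2$-surfaces of genus one with the same normal Euler number and the same boundary $K$, where $|\det K|=1$. Then $F_0$ and $F_1$ are equivalent.*

*Proof.* **Step 1: identifying the boundaries.** Choose normal disc bundles $\nu_i$ that agree over $K$, and let $X_i$ be the exteriors. Choose a homeomorphism $\varphi\colon F_0\to F_1$ of Möbius bands that is the identity on $K$.

Since $F_i$ deformation retracts to its core $c_i$, the boundary of a membrane on $c_i$ extends to a unit section $s_i$ of $\nu_i$. The framing $s_i|_K$ is determined by the normal Euler number. So after a homotopy, $s_0=s_1$ over $K$.

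There is a unique fibrewise isometry $\nu_0\to\nu_1$ that covers $\varphi$, takes $s_0$ to $s_1$, and preserves the orientation of the total space. Indeed, locally there are two isometries with the first two properties, and exactly one has the third. Over $K$ this map is the identity. Together with the identity of $S^3$, it gives a homeomorphism $g\colon\partial X_0\to\partial X_1$. It suffices to extend $g$ over the exteriors.

**Step 2: $g$ extends stably.** The group $H_1(\partial X_i)$ is generated by a meridian and $s_i(c_i)$. In $\pi_1X_i$ the first is nontrivial and the second is trivial. Hence $g$ respects the surjections $\pi_1(\partial X_i)\to\mathbb Z_2$. By van Kampen's theorem, both inclusions of $X_i$ into $M=X_0\cup_g-X_1$ are isomorphisms on $\pi_1$.

We have $\chi(X_i)=1$, so $\chi(M)=2$ and $b_2(M)=0$. In particular $M$ has signature zero. By Wu's formula, $w_2(M)$ vanishes on integral classes, so it lies in the subgroup
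$$\operatorname{Ext}(H_1M,\mathbb Z_2)\subset H^2(M;\mathbb Z_2).$$
This subgroup injects into $H^2(X_0;\mathbb Z_2)$, because $H_1X_0\to H_1M$ is an isomorphism. Since $X_0$ is spin, $w_2(M)=0$.

By (F4), for some $k$ the map $g$ extends to a homeomorphism
$$X_0\,\#\,k(S^2\times S^2)\cong X_1\,\#\,k(S^2\times S^2). \tag{5}$$

**Step 3: lowering $k$.** Suppose $k\ge1$, and use (5) to regard both sides as one manifold $N$. By Lemma 3, $j$ identifies $\pi_2X_0$ with $2L(F_0)$. Its generator $x$ satisfies $Tx=-x$ and $x\cdot x=\pm4$. So $(\pi_2N,\lambda)$ is the form (3).

Call an embedded sphere $S\subset N$ *admissible* if it represents a vertex of $\Gamma$ and $\pi_1(N\setminus S)\to\pi_1N$ is an isomorphism. By (F2), every vertex is represented by an admissible sphere. Such a sphere has square zero, and surgery on it gives a manifold $N_S$ with fundamental group $\mathbb Z_2$.

Suppose that admissible spheres $S$ and $S'$ represent adjacent vertices. Attach 3-handles to $N\times[0,1]$ along $S\times\{0\}$ and $S'\times\{1\}$. The result is a cobordism rel boundary from $N_S$ to $N_{S'}$, and both ends include by $\pi_1$-isomorphisms. Relative to either end it has one 2-handle and one 3-handle. The boundary map $\Lambda\to\Lambda$ is, up to a unit, multiplication by the unit $\lambda(S,S')$. So this is an $h$-cobordism, and $N_S\cong N_{S'}$ rel boundary by (F3).

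By Lemma 5, any two vertices, equal or not, are joined by a walk of positive length. Hence $N_S$ is independent of the admissible sphere $S$, up to homeomorphism rel boundary. Apply this to the spheres $S^2\times\{\mathrm{pt}\}$ in the last summands on the two sides of (5). We obtain an extension of $g$ as in (5), with $k-1$ in place of $k$. By induction, $g$ extends to a homeomorphism $X_0\to X_1$. ∎

## 6. Proofs of the main results

*Proof of Theorem 1.* By (F1), it suffices to show that $F_0$ and $F_1$ are equivalent.

Suppose the surfaces are closed. Up to equivalence, each meets the lower hemisphere of $S^4$ in the same trivial disc. Removing this ball pair changes neither the knot group nor the lattice, and leaves surfaces in $B^4$ bounded by the same unknot. So it is enough to treat surfaces in $B^4$.

We use induction on the common rank $h$ of the lattices. If $h=1$, the normal Euler numbers agree by (F5), and Proposition 6 applies.

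If $h\ge2$, write $L(F_0)\cong L(F_1)\cong\langle\varepsilon\rangle\oplus L'$ with $L'$ diagonal. The lattice $L'$ is nonzero and hence odd. By Proposition 4, $F_i=F_i'\#P_\varepsilon$, where the $F_i'$ are $\mathbb Z_2$-surfaces with boundary $K$ and lattice $L'$. They are equivalent by induction. Therefore so are $F_0$ and $F_1$. ∎

*Proof of Corollary 2.* By Section 3, after puncturing in the closed case, $L(F)$ is odd and unimodular of rank $h$. By (F5), its signature is $\sigma(K)-e/2$. So it is definite exactly when $e$ is extremal.

An odd unimodular lattice is diagonal if it is indefinite or has rank at most 8 [MH, Chapter II, §§4, 6]. A diagonal lattice is determined by its rank and signature. Theorem 1 now gives (B) in the stated range.

The lattices of unknotted surfaces are exactly the nonzero diagonal lattices. By Theorem 1, a closed $\mathbb Z_2$-surface is therefore unknotted if and only if its lattice is diagonal. This gives (A) in the stated range.

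If $F$ is smooth and closed, its double branched cover is a smooth closed simply connected 4-manifold. By Donaldson's theorem [Do], $L(F)$ is then diagonal in the definite case as well. ∎

The examples of [CG] show that the bound $h\le8$ cannot be improved.
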